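# The Bochner–Riesz problem for Hermite expansions in dimensions two, three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $L^p$ summability index of Hermite expansions on $\mathbb R^2$ for every $p$, and extend the known sharp range in every higher dimension. Using in addition the recent extension theorem for the paraboloid, we determine the index for every $p$ on $\mathbb R^3$ and $\mathbb R^4$, and find in every dimension the exact range of $p$ for which the means of all positive orders converge. We also prove a Hörmander theorem of sharp order for Hermite multipliers and pseudo-multipliers. The main new step is to remove the caustics by averaging over the $d$ commuting one-dimensional oscillator flows.

## 1. Introduction

Let $d\ge2$ and $H=-\Delta+|x|^2=H_1+\dots+H_d$, where $H_j=-\partial_j^2+x_j^2$. The spectrum of $H$ is $2\mathbb N_0+d$, and $\Pi_\mu$ denotes the projection onto the eigenspace with eigenvalue $\mu$. The basic multiplier problem for $H$ is to decide when the Bochner–Riesz means $S^\delta_\lambda=(1-H/\lambda)_+^\delta$ satisfy
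$$\sup_{\lambda>0}\|S^\delta_\lambda\|_{L^p(\mathbb R^d)\to L^p(\mathbb R^d)}<\infty. \tag{1.1}$$
For $p<\infty$, this is equivalent to $S_\lambda^\delta f\to f$ in $L^p$ for all $f\in L^p$. Put $p^*=\max(p,p')$, $\sigma=|\frac12-\frac1p|$, and
$$\alpha(p)=\max\Big\{0,\ \tfrac13\big((d+1)\sigma-\tfrac12\big),\ d\sigma-\tfrac12\Big\}.$$
This function is piecewise linear in $\sigma$, with corners at
$$p^*=\frac{2(d+1)}d\qquad\text{and}\qquad p^*=\frac{2(2d-1)}{2d-3}. \tag{1.2}$$
Finally, let
$$p_d=\frac{2(3d+1)}{3d-3}\quad(d\text{ odd}),\qquad p_d=\frac{2(3d+2)}{3d-2}\quad(d\text{ even}).$$

### Previous results

In dimension one, the index was found by Askey–Wainger and Thangavelu; see [T1]. For $d\ge2$ and $p\ne2$, transplantation [KST] shows that the Euclidean condition $\delta>\max(0,d\sigma-\frac12)$ is necessary. Thangavelu [T1] proved it sufficient for $p^*=\infty$, and Karadzhov [K] for $p^*\ge 2d/(d-2)$. To my knowledge, no sharp global result was known for any other $p\neq2$. In particular, none was known in the plane for $1<p<\infty$, $p\ne2$.

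Lee and Ryu [LR] showed that the Euclidean condition is not always sufficient: (1.1) requires $\delta\ge\alpha(p)$. They asked whether (1.1) holds up to this bound, and wrote that the problem "seems to be beyond reach". For $p>p_d$ they proved sharp *local* estimates, with cutoffs that exclude the caustics and the turning sphere $|x|^2=\lambda$. Earlier local estimates are in [T2]. Schippa [Sc] related the global problem to local smoothing for the Hermite wave equation.

### New results

Some cases below use the extension estimate for the paraboloid:
$$\Big\|\int_{[-1,1]^n}e^{i(X\cdot\xi+S|\xi|^2)}g(\xi)\,d\xi\Big\|_{L^q(\mathbb R^{n+1})}\lesssim\|g\|_q\quad\text{for all }q>\frac{2(n+1)}n. \tag{$E_n$}$$
The case $(E_1)$ is the classical theorem of Fefferman and Zygmund [Z]. The case $(E_2)$ is proved in the 2026 preprint [O1], and the general case in the 2026 preprint [O2]; see also [W, §1.1]. I use these as black boxes. **Cases marked † use $(E_d)$. All other cases use only results published in journals and books.**

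**Theorem 1.** *Let $1\le p\le\infty$ and $\delta>\alpha(p)$. Then (1.1) holds in each of the following cases:*

- (a) *$d=2$;*
- (b) *$d\ge3$ and $p^*\ge p_d$;*
- (c)† *$d\ge 3$ and $p^*\le 2(d+1)/d$;*
- (d)† *$d=3$ or $d=4$.*

This answers the question of Lee and Ryu for $d=2,3,4$. It also follows that, in every dimension (using $(E_d)$ if $d\ge3$), the means of all positive orders converge in $L^p$ if and only if
$$\frac{2(d+1)}{d+2}\le p\le\frac{2(d+1)}d.$$
The range $2(d+1)/d<p^*<p_d$ remains open for $d\ge5$. I do not treat the endpoint $\delta=\alpha(p)$.

The second theorem concerns the pseudo-multipliers $m(x,H)f(x)=\sum_\mu m(x,\mu)\Pi_\mu f(x)$. Fix $\psi\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}\mu)=1$ for $\mu>0$.

**Theorem 2.** *Let $2\le p<\infty$, and assume one of the following:*
$$p=2;\qquad p\ge\tfrac{2(d+1)}{d-1};\qquad p\le\tfrac{2(d+1)}{d}\ (\dagger);\qquad d=2\ (\dagger).$$
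*Let $s>\alpha(p)+\frac12$ and $0<\gamma\le 1$. If*
$$\sup_{x,j}\|\psi(\cdot)\,m(x,2^j\cdot)\|_{W^{s,2}(\mathbb R)}<\infty,\qquad |m(x,\mu)-m(y,\mu)|\le C|x-y|^\gamma,$$
*then $m(x,H)$ is bounded on $L^p$. Moreover, $f\mapsto\sup_\lambda|S^\delta_\lambda f|$ is bounded on $L^p$ for $\delta>\alpha(p)$.*

The threshold for $s$ is sharp, even when $m$ is independent of $x$. Indeed, $(1-\mu/\lambda)^\delta_+$ satisfies the hypothesis uniformly in $\lambda$ when $s<\delta+\frac12$, and $s>\frac12$ is needed to make $m$ bounded.

Sharp multiplier and maximal theorems were previously known in Karadzhov's range [COSY, CLSY]. For pseudo-multipliers and $p>2$, Bagchi and Thangavelu [BT] assume $[d/2]+1$ differences in $\mu$, a derivative in $x$, and a priori $L^2$ boundedness. They also obtain weighted bounds, which are not considered here. Later sufficient conditions are in [CR, LN, BG].

### The method

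Let $u$ be an eigenfunction of $H$, and put
$$U(\theta)=e^{-i\theta_1H_1}\cdots e^{-i\theta_dH_d},\qquad\theta\in\mathbb R^d.$$
For every small $\theta$, we can recover $u$ from $U(\theta)u$ by a short-time oscillatory integral operator, which has no caustics. We may therefore average over $\theta$. On average, $U(\theta)$ is essentially bounded on $L^4(\mathbb R^d)$, by $(E_1)$ in each variable. Near the turning sphere only very small $\theta$ can be used, and the cost of this restriction matches the lower bound of Lee and Ryu exactly.

The use of Mehler's formula to reach Carleson–Sjölin operators follows [LR]. The scales near the turning sphere are those of [KT].

**Notation.** We write $\langle t\rangle=1+|t|$, and $\mathcal M$ is the Hardy–Littlewood maximal operator. The numbers $\varepsilon>0$ and $N$ are arbitrarily small and arbitrarily large, respectively. They may change from line to line, and implicit constants may depend on them.

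## 2. Quoted results

**(A) Mass near the turning sphere.** If $Hu=\mu u$ and $K\ge\mu^{1/3}$, then
$$\int_{|x|^2\ge\mu-K}|u|^2\lesssim (K/\mu)^{1/2}\|u\|_2^2 .$$
This is the case $p=2$ of Koch–Tataru [KT, Theorem 3], summed over dyadic annuli.

**(B) Carleson–Sjölin operators.** Call $(q,p)$ *admissible* if either $q=p=p_d$, or $q=2$ and $\frac{2(d+1)}{d-1}\le p\le\infty$. Let
$$\Omega=\{(X,Y)\in\mathbb R^{2d}:|X|<2,\ \tfrac12<|X-Y|<3\}.$$
Given $\varepsilon>0$, let $\phi$ be real and sufficiently close to $2|X-Y|$ in $C^k(\Omega)$, with $k$ sufficiently large. Let $b$ be supported in a fixed compact subset of $\Omega$. Then, for admissible $(q,p)$ and $\Lambda\gtrsim1$,
$$\Big\|\int e^{i\Lambda\phi(X,Y)}b(X,Y)g(Y)\,dY\Big\|_p\lesssim\Lambda^{-d/p+\varepsilon}\|g\|_q,$$
uniformly for $\phi,b$ in bounded subsets of $C^\infty$.

Indeed, after a partition of unity and freezing one coordinate of $Y$, the phase is of Hörmander type with definite second fundamental form. The case $q=2$ is then Stein's theorem [St, Chapter IX]. The case $q=p=p_d$ is due to Carleson–Sjölin and Hörmander for $d=2$, to Lee for $d=3$, and to Guth–Hickman–Iliopoulou in general [GHI, Theorem 1.2]. These estimates are proved uniformly over classes of normalized phases, which gives the stated stability under perturbation.

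**(C) Littlewood–Paley theory.** For $\varphi\in C_c^\infty((0,\infty))$ and $1<p<\infty$,
$$\Big\|\Big(\sum_j|\varphi(2^{-j}H)f|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\qquad \Big\|\sum_j\varphi(2^{-j}H)F_j\Big\|_p\lesssim\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_p .$$
These follow from the multiplier theorem in [T1, Chapter 4], by randomization and duality.

## 3. Averaging over $d$ times

Mehler's formula on $\mathbb R^n$ is
$$e^{-zH}(x,y)=(2\pi\sinh 2z)^{-n/2}\exp\Big(-\frac{(|x|^2+|y|^2)\cosh2z-2x\cdot y}{2\sinh 2z}\Big).$$
Let $z=a+it$ with $0<a\le1$, and put $D=\sinh^22a+\sin^22t$ and $\beta=\cos 2t/\cosh 2a$. Taking the real part of the exponent and completing the square gives
$$|e^{-zH}(x,y)|=(2\pi)^{-n/2}D^{-n/4}\exp\Big(-\frac{\tanh 2a}2|x|^2-\frac{\sinh4a}{4D}|y-\beta x|^2\Big). \tag{3.1}$$
We have $a^2\lesssim D\lesssim a^2+t^2$ and $(1-\beta)^2\lesssim a^2+t^2$. Hence, for some $c_0>0$,
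$$|e^{-zH}(x,y)|\lesssim a^{-n/2}\exp\Big(-\frac{2c_0a|x-y|^2}{a^2+t^2}\Big). \tag{3.2}$$
In particular, if $\lambda,R\ge1$ and $|t|\le R/\lambda$, then
$$|e^{-(1/\lambda+it)H}(x,y)|\lesssim\lambda^{n/2}e^{-c_0\sqrt\lambda|x-y|}\qquad\text{for }|x-y|\ge R^2\lambda^{-1/2}. \tag{3.3}$$
When $R=1$, this holds for all $x,y$.

The next lemma adapts Rogers's passage from restriction to Schrödinger smoothing [R].

**Lemma 3.** *Assume $(E_n)$ and let $q_n=2(n+1)/n$. On $\mathbb R^n$, for $\lambda\ge1$ and $T\ge1/\lambda$,*
$$\int_{-T}^T\|e^{-(1/\lambda+it)H}f\|_{q_n}^{q_n}\,dt\lesssim T(\lambda T)^\varepsilon\|f\|_{q_n}^{q_n}.$$

*Proof.* Write $W_t=e^{-(1/\lambda+it)H}$. The integrand is $\pi/2$-periodic, because $e^{-i\pi H/2}$ is a unimodular multiple of the reflection $f(x)\mapsto f(-x)$. The range $|t|\le1/\lambda$ is covered by (3.3). By dyadic summation, it suffices to treat $J=\{T/2\le|t|\le T\}$ with $1/\lambda\le T\le\pi/4$.

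Put $R=\lambda T$. We show that, for $q>q_n$,
$$\int_J\|W_tf\|_q^q\,dt\lesssim T R^{3n(q-q_n)/2}\|f\|_q^q. \tag{3.4}$$
Interpolating with the trivial $L^2$ bound and taking $q$ close to $q_n$ then proves the lemma.

Tile $\mathbb R^n$ by cubes $Q$ of side $L=R^2\lambda^{-1/2}$. By (3.3), the function $\sum_Q1_{(3Q)^c}W_t(1_Qf)$ has $L^q$ norm $O(\|f\|_q)$. The cubes $3Q$ have bounded overlap, so we may assume that $f$ is supported in one cube. Then (3.3), with $t=0$ and $R=1$, gives $\sum_Q\|1_Qe^{-H/\lambda}f\|_q\lesssim\|f\|_q$. It therefore suffices to estimate $e^{-itH}g$ for $g$ supported in a single cube, with centre $y_0$.

Let $\mathcal E$ be the operator in $(E_n)$, and let $\tilde g(\xi)=g(y_0+L\xi)$. Mehler's formula gives
$$|e^{-itH}g(x)|\approx T^{-n/2}L^n|\mathcal E\tilde g(X,S)|,\qquad X=\frac{L(y_0\cos2t-x)}{\sin 2t},\quad S=\frac{L^2\cot 2t}2 .$$
On each half of $J$ this change of variables is injective, and $dx\,dt\approx(T/L)^{n+2}dX\,dS$. Thus $(E_n)$ yields
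$$\int_J\|e^{-itH}g\|_q^q\,dt\lesssim T\,(L^2/T)^{nq/2-n-1}\|g\|_q^q.$$
Since $L^2/T=R^3$, this proves (3.4). ∎

Apply Lemma 3 with $n=1$ successively in each pair of variables $(x_j,\theta_j)$, using Fubini's theorem. Since only $(E_1)$ is needed, we obtain in every dimension
$$\int_{[-T,T]^d}\|U(\theta)e^{-H/\lambda}f\|_4^4\,d\theta\lesssim T^d(\lambda T)^\varepsilon\|f\|_4^4\qquad(T\ge1/\lambda). \tag{3.5}$$

## 4. Spectral windows and the turning region

In Sections 4–6 we assume
$$1\le\nu\le\lambda,\qquad R=\lambda/\nu,\qquad E\in I=[\lambda/8,8\lambda].$$
A *cutoff* is a smooth function $\chi$ supported in $[-1,1]$. All estimates are uniform over families of cutoffs that are bounded in $C^\infty$. Put
$$u_E=\chi\Big(\frac{H-E}\nu\Big)f,\qquad Gf=\Big(\int_I|u_E|^2\frac{dE}\nu\Big)^{1/2}.$$
Both theorems will follow from the next proposition, which is proved in Section 6.

**Proposition 4.**

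1. *For $p$ as in Theorem 2, and for $p=\infty$, we have $\|Gf\|_p\lesssim R^{\alpha(p)+\varepsilon}\|f\|_p$.*
2. *For $p$ as in Theorem 1, we have $\|u_E\|_p\lesssim R^{\alpha(p)+\varepsilon}\|f\|_p$.*

Plancherel's theorem in $E$ gives
$$\int_{\mathbb R}\Big|\chi\Big(\frac{H-E}\nu\Big)g(x)\Big|^2\frac{dE}\nu=\frac1{2\pi}\int|\hat\chi(t)|^2|e^{itH/\nu}g(x)|^2dt. \tag{4.1}$$
For $K\ge\nu$, the functions $\chi^*(z)=e^{\nu z/K}\chi(z)$ form a bounded family of cutoffs, and
$$u_E=e^{E/K}e^{-H/K}\chi^*\Big(\frac{H-E}\nu\Big)f. \tag{4.2}$$
Taking $K=\lambda$, we obtain
$$Gf(x)^2\lesssim\int\langle t\rangle^{-N}|e^{-(1/\lambda+it/\nu)H}f(x)|^2dt. \tag{4.3}$$
Also, if $I'\subset I$ is an interval of length $\nu$ containing $E$, then
$$|u_E(x)|^2\lesssim\int_{I'}\big(|u_{E'}(x)|^2+|\nu\partial_{E'}u_{E'}(x)|^2\big)\frac{dE'}\nu. \tag{4.4}$$
The second term corresponds to the cutoff $\chi'$. Thus bounds for $G$ imply bounds for $u_E$.

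### Scales

We decompose according to the size $K$ of the kinetic energy $E-|x|^2$. Let $K_0=\max(\nu,\lambda^{1/3})$. For $K\ge K_0$, define
$$Z_K(E)=\{x:E-|x|^2\le K\},\qquad A_K(E)=\{x:K<E-|x|^2\le2K\},$$
$$r_K=\min\{1,\nu(K/\lambda)^{1/2}\},\qquad t_K=r_K/\nu,\qquad \ell_K=t_KK^{1/2},\qquad R_K=t_KK .$$
Here $t_K$ is a time during which the classical motion in $A_K(E)$ is nearly free, and $\ell_K$ is the corresponding distance.

The space $\mathbb R^d$ is the union of $Z_{K_0}(E)$ and the $O(\log 2R)$ sets $A_K(E)$ with $K=2^kK_0\le8\lambda$, $k\ge0$. Checking the two cases in the definition of $r_K$ gives
$$R_{K_0}=1,\qquad 1\le R_K\lesssim R\,r_K^3\quad(K_0\le K\le8\lambda).$$
In particular, $R^{-1/3}\lesssim r_K\le1$. For these $K$ and all $p\ge2$, it follows that
$$\Gamma_K(p):=R_K^{\max(0,\,d\sigma-1/2)}\,r_K^{1/2-(d+1)\sigma}\lesssim R^{\alpha(p)}. \tag{4.5}$$
To see this, replace $R_K$ by $Rr_K^3$, and evaluate the resulting power of $r_K$ at the endpoints $1$ and $R^{-1/3}$.

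Define
$$G_Kf(x)=\Big(\int_I1_{Z_K(E)}(x)|u_E(x)|^2\frac{dE}\nu\Big)^{1/2}.$$

**Lemma 5.** *For every $K\ge K_0$:*

- (i) $\|1_{Z_K(E)}u_E\|_2\lesssim r_K^{1/2}\|u_E\|_2$ *and* $\|G_Kf\|_2\lesssim r_K^{1/2}\|f\|_2$;
- (ii) $\|G_Kf\|_\infty\lesssim(K/\nu)^{d/2}\|f\|_\infty$;
- (iii) $\|G_Kf\|_{L^2(B)}\lesssim(K/\nu)^\varepsilon\rho^{d/2}\|f\|_\infty$ *for every ball $B$ of radius $\rho=K^{1/2}/\nu$.*

*Proof.* (i) We may assume $r_K<1$, so that $\nu\le\lambda^{1/3}$. Then $u_E$ is a sum of $O(\nu)$ orthogonal eigenfunctions with eigenvalues $\mu\approx\lambda$. For each of them, $Z_K(E)\subset\{|x|^2\ge\mu-3K\}$ and $3K\ge\mu^{1/3}$. By (A) and Cauchy–Schwarz,
$$\|1_{Z_K(E)}u_E\|_2^2\lesssim\nu(K/\lambda)^{1/2}\|u_E\|_2^2.$$
Integrating in $E$ gives the second assertion.

(ii) Let $V(x)=\min(|x|^2,8\lambda)$. On $Z_K(E)$ we have $E\le V+K$. So (4.1) and (4.2) give
$$G_Kf(x)^2\lesssim\int\langle t\rangle^{-N}|\mathcal B_tf(x)|^2dt,\qquad \mathcal B_t=e^{V/K}e^{-(1/K+it/\nu)H}. \tag{4.6}$$
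Since $\frac12\tanh2a\ge a-\frac43a^3$ and $V/K^3\le8$, formula (3.1) shows that
$$|\mathcal B_t(x,y)|\lesssim D^{-d/4}\exp\Big(-\frac{|y-\beta x|^2}{KD}\Big),\qquad K^{-2}\lesssim D\lesssim\frac{\langle t\rangle^2}{\nu^2},\quad|\beta|\le1. \tag{4.7}$$
The integral of this kernel in $y$ is $O((\langle t\rangle K/\nu)^{d/2})$. This proves (ii).

(iii) At $t=0$ we have $D\approx K^{-2}$ and $\beta\approx1$, so Schur's test gives $\|\mathcal B_0\|_{2\to2}\lesssim1$. By unitarity, $\|\mathcal B_t\|_{2\to2}\lesssim1$ for all $t$.

Let $x_0$ be the centre of $B$. Let $B'$ be the ball with centre $\beta x_0$ and radius $C(K/\nu)^\varepsilon\langle t\rangle\rho$, where $C$ is large. Then
$$\|\mathcal B_t(1_{B'}f)\|_2\lesssim|B'|^{1/2}\|f\|_\infty.$$
Since $KD\lesssim\langle t\rangle^2\rho^2$, (4.7) gives, on $B$,
$$|\mathcal B_t(1_{(B')^c}f)|\lesssim(\langle t\rangle K/\nu)^{d/2}e^{-(K/\nu)^{2\varepsilon}}\|f\|_\infty\lesssim\langle t\rangle^{d/2}\|f\|_\infty.$$
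Inserting both bounds in (4.6) proves (iii). ∎

Interpolate (i) and (ii) with $K=2K_0$, and note that $K_0/\nu=1/r_{K_0}$. Also $Z_{K_0}(E)\subset Z_{2K_0}(E')$ when $|E-E'|\le\nu$, so (4.4) applies. We obtain
$$\|G_{K_0}f\|_p+\|u_E\|_{L^p(Z_{K_0}(E))}\lesssim\Gamma_{K_0}(p)\|f\|_p\qquad(2\le p\le\infty). \tag{4.8}$$
It remains to treat the sets $A_K(E)$.

## 5. A family of reproducing formulas

Fix $K_0\le K\le8\lambda$, and a nonnegative $\eta\in C_c^\infty((1,2))$ with integral one. Let $c>0$ be a small constant, depending only on $d,p,\varepsilon$. Put $\tau=ct_K$ and $\mathbf 1=(1,\dots,1)$. For $\zeta\in[-c,c]^d$, define
$$T_\zeta=\int\eta(t)e^{i\tau tE}\,U\big(\tau(t\mathbf 1-\zeta)\big)\,dt .$$
Then $T_\zeta U(\tau\zeta)=\hat\eta(\tau(H-E))$. Since $\tau\nu\le c$, the functions $\chi_K(z)=\chi(z)/\hat\eta(\tau\nu z)$ form a bounded family of cutoffs. Setting $v_E=\chi_K((H-E)/\nu)f$, we have the exact identity
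$$u_E=T_\zeta\,U(\tau\zeta)v_E\qquad\text{for every }\zeta\in[-c,c]^d. \tag{5.1}$$

**Lemma 6.** *Let $(q,p)$ be admissible and $x_0\in A_K(E)$. If $c$ is small enough, then, uniformly in $\zeta$,*
$$\|T_\zeta g\|_{L^p(B(x_0,2c\ell_K))}\lesssim R_K^{d\sigma-1/2+\varepsilon}\,\ell_K^{d/p-d/q}\,\big\|\langle(\cdot-x_0)/\ell_K\rangle^{-N}g\big\|_q .$$

*Proof.* Put $K'=E-|x_0|^2$, $\Lambda=\tau K'$ and $\ell=2\tau\sqrt{K'}$. Then $\Lambda\approx R_K$, $2c\ell_K\le\ell\le 3c\ell_K$ and $\ell^2=4\tau\Lambda$.

The one-dimensional propagator at a small time $\theta>0$ has kernel
$$(2\pi i\sin2\theta)^{-1/2}\exp\Big(\frac i4\big[(x-y)^2\cot\theta-(x+y)^2\tan\theta\big]\Big).$$
Substitute $x=x_0+\ell X$, $y=x_0+\ell Y$ and $\theta_j=\tau(t-\zeta_j)$. Up to the constant factor $\exp(i\tau\sum_j\zeta_jx_{0,j}^2)$, the kernel of $T_\zeta$ with respect to $dY$ is
$$\Lambda^{d/2}\int e^{i\Lambda\Phi(t,X,Y)}a(t)\,dt.$$
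Here $a$ is supported in $\operatorname{supp}\eta$ and has uniformly bounded derivatives, and
$$\Phi=t+\sum_j(X_j-Y_j)^2\,\tau\cot\theta_j-\frac1\Lambda\sum_j\Big[x_{0,j}^2(\tan\theta_j-\theta_j)+\Big(\ell x_{0,j}(X_j+Y_j)+\frac{\ell^2}4(X_j+Y_j)^2\Big)\tan\theta_j\Big].$$

We have $|x_0|^2\le8\lambda$, $\tau\le c$ and $\tau^2\lambda\le c^2K'$. Therefore, with constants independent of $c$,
$$\frac{|x_0|^2\tau^3}\Lambda=O(c^2),\qquad\frac{\ell|x_0|\tau}\Lambda=O(c),\qquad\frac{\ell^2\tau}\Lambda=O(c^2),\qquad\tau\cot\theta_j=\frac1t+O(c).$$
The same bounds hold for the $t$-derivatives of the corresponding terms. Thus
$$\Phi=t+\frac{|X-Y|^2}t+P(t,X,Y),$$
where $P$ is a polynomial of degree at most two in $(X,Y)$ whose coefficients are $O_k(c)$ in $C^k([\frac14,5])$ for every $k$.

Let $|X|\le2$. If $|X-Y|\le\frac34$ or $|X-Y|\ge\frac52$, then on $[1,2]$ we have $|\partial_t\Phi|\gtrsim\langle Y\rangle^2$ and $|\partial_t^k\Phi|\lesssim_k\langle Y\rangle^2$. Integration by parts bounds this part of the kernel by $C_N(\Lambda\langle Y\rangle)^{-N}$, which is acceptable.

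For $(X,Y)\in\Omega$, the phase has exactly one critical point in $[\frac14,5]$. It is nondegenerate and close to $t=|X-Y|$. The critical value $\phi$ satisfies $\|\phi-2|X-Y|\|_{C^k(\Omega)}=O_k(c)$. By stationary phase with parameters, the kernel equals
$$\Lambda^{(d-1)/2}e^{i\Lambda\phi(X,Y)}b(X,Y),$$
with $b$ uniformly bounded in $C^\infty$.

Insert a function in $C_c^\infty(\Omega)$ equal to one on $\{|X|\le1,\ \frac34\le|X-Y|\le\frac52\}$, and apply (B). The resulting norm is at most a constant times
$$\Lambda^{(d-1)/2-d/p+\varepsilon}=\Lambda^{d\sigma-1/2+\varepsilon}.$$
Rescaling proves the lemma. ∎

Tile $\mathbb R^d$ by cubes $Q$ of diameter $c\ell_K$, independently of $E$. For dyadic $M\ge1$, let $Q_M$ be the ball concentric with $Q$ of radius $2M\ell_K$. For fixed $M$, these balls have overlap $O(M^d)$.

If $x_0\in A_K(E)$ and $|y-x_0|\le M\ell_K$, then, since $\ell_K\le K/\sqrt\lambda$,
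$$E-|y|^2\le2K+2|x_0|M\ell_K\le8MK.$$
Choose $x_0\in Q\cap A_K(E)$ whenever this set is nonempty. Then (5.1) and Lemma 6 give, for every $\zeta\in[-c,c]^d$,
$$\|u_E\|_{L^p(Q\cap A_K(E))}\lesssim R_K^{d\sigma-1/2+\varepsilon}\ell_K^{d/p-d/q}\sum_MM^{-N}\big\|1_{Z_{8MK}(E)}U(\tau\zeta)v_E\big\|_{L^q(Q_M)}. \tag{5.2}$$

The next lemma controls the right side on average in $\zeta$.

**Lemma 7.** *For $2\le p\le4$ and $M\ge1$,*
$$\Big(\int_{[-c,c]^d}\big\|1_{Z_{8MK}(E)}U(\tau\zeta)v_E\big\|_p^p\,d\zeta\Big)^{1/p}\lesssim M^{1/4}R^\varepsilon\,r_K^{1/2-(d+1)\sigma}\|f\|_p .$$

*Proof.* The operator $U(\tau\zeta)$ is unitary and commutes with $H$. So the case $p=2$ follows from Lemma 5(i) and the bound $r_{8MK}\lesssim M^{1/2}r_K$.

For $p=4$, discard the indicator function. By (4.2), with $\lambda$ in place of $K$, and Fourier inversion,
$$v_E=\int a(t)e^{-itH/\nu}e^{-H/\lambda}f\,dt,\qquad|a(t)|\lesssim\langle t\rangle^{-N}.$$
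Let $F(\theta)=\|U(\theta)e^{-H/\lambda}f\|_4^4$. Hölder's inequality gives
$$\int_{[-c,c]^d}\|U(\tau\zeta)v_E\|_4^4\,d\zeta\lesssim\int_{\mathbb R}\int_{[-c,c]^d}\langle t\rangle^{-N}F(\tau\zeta+t\mathbf 1/\nu)\,d\zeta\,dt .$$
Substitute $\theta=\tau\zeta+t\mathbf 1/\nu$ for $\zeta$. For fixed $\theta$, the variable $t$ lies in an interval of length at most $2c\tau\nu$, on which $\langle t\rangle\approx\langle\nu\theta\rangle$. Hence the right side is at most a constant times
$$\tau^{1-d}\nu\int\langle\nu\theta\rangle^{-N}F(\theta)\,d\theta\lesssim(\tau\nu)^{1-d}R^\varepsilon\|f\|_4^4.$$
The last step uses (3.5) with $T=2^k/\nu$, $k\ge0$.

Since $\tau\nu=cr_K$, the $L^4$ operator norm is $O(R^\varepsilon r_K^{-(d-1)/4})$. This is the assertion for $\sigma=\frac14$. Riesz–Thorin interpolation finishes the proof. ∎

## 6. Proofs of Proposition 4 and Theorem 1

**Proof of Proposition 4(1).** Let $\frac{2(d+1)}{d-1}\le p\le\infty$. Use (5.2) with $q=2$ and $\zeta=0$, and take the $L^2(dE/\nu)$ norm. Minkowski's inequality gives
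$$\Big\|\Big(\int_I1_{A_K(E)}|u_E|^2\frac{dE}\nu\Big)^{1/2}\Big\|_{L^p(Q)}\lesssim R_K^{d\sigma-1/2+\varepsilon}\ell_K^{-d\sigma}\sum_MM^{-N}\|G_{8MK}f\|_{L^2(Q_M)}, \tag{6.1}$$
where $G_{8MK}$ is formed with the cutoff $\chi_K$.

Consider the map $f\mapsto(\|G_{8MK}f\|_{L^2(Q_M)})_Q$. By Lemma 5(i), its $L^2\to\ell^2$ norm is $O(M^Cr_K^{1/2})$. Since $K^{1/2}/\nu=\ell_K/r_K\ge\ell_K$, Lemma 5(iii) shows that its $L^\infty\to\ell^\infty$ norm is $O(M^CR^\varepsilon(\ell_K/r_K)^{d/2})$. Each entry is the norm of a Hilbert-space-valued linear function of $f$. By interpolation, the $L^p\to\ell^p$ norm is therefore
$$O\big(M^CR^\varepsilon\ell_K^{d\sigma}r_K^{1/2-(d+1)\sigma}\big).$$
So the $\ell^p$ norm in $Q$ of (6.1) is $O(R^\varepsilon\Gamma_K(p)\|f\|_p)$. Sum over $K$, add (4.8), and use (4.5). This proves the claim for $p\ge\frac{2(d+1)}{d-1}$.

The case $p=2$ follows from the spectral theorem. Assuming $(E_d)$, the case $p=2(d+1)/d$ follows from (4.3), Hölder's inequality, and Lemma 3 with $n=d$ and $T=2^k/\nu$. The remaining cases follow by interpolation. For $d=2$, note that the corners (1.2) are $3$ and $6=\frac{2(d+1)}{d-1}$. ∎

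**Proof of Proposition 4(2).** By duality, assume $p\ge2$. By (4.4), the estimate holds for every exponent in part (1). This covers case (c), and covers $p\ge\frac{2(d+1)}{d-1}$ without using $(E_d)$.

Now let $p=q=p_d$, and note that $p_d\le4$. In (5.2), take the $\ell^p$ norm in $Q$ and then the $L^p$ norm in $\zeta$. The left side does not depend on $\zeta$, so Lemma 7 gives
$$\|u_E\|_{L^p(A_K(E))}\lesssim R^\varepsilon\Gamma_K(p)\|f\|_p\qquad(p=p_d). \tag{6.2}$$
Together with (4.8) and (4.5), this proves the estimate at $p_d$.

For $d\ge3$ we have $p_d\ge\frac{2(2d-1)}{2d-3}$. Thus $\alpha$ is linear in $1/p$ on $[p_d,\infty]$, and interpolation gives case (b).

For $d=3,4$, the exponents $p_3=\frac{10}3$ and $p_4=\frac{14}5$ are equal to $\frac{2(2d-1)}{2d-3}$. So we have the estimate at both corners (1.2), and interpolation gives case (d).

Finally, let $d=2$, so that $p_2=4$. The operator $f\mapsto1_{A_K(E)}u_E$ has $L^4$ norm $O(R^\varepsilon r_K^{-1/4})$ by (6.2), and $L^2$ norm $O(r_K^{1/2})$ by Lemma 5(i). Hence its $L^3$ norm is $O(R^\varepsilon)$. Since $\Gamma_{K_0}(3)=1$, summing over $K$ and adding (4.8) proves the estimate at $p=3$ without $(E_2)$. Interpolation between $p=2,3,6,\infty$ gives case (a). ∎

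**Proof of Theorem 1.** We may assume $\lambda\ge d$. Decomposing dyadically in $\lambda-H$ gives
$$S_\lambda^\delta=\sum_{\substack{1\le\nu\le4\lambda\\ \nu\text{ dyadic}}}(\nu/\lambda)^\delta\,\chi\Big(\frac{H-\lambda}\nu\Big)+O(\lambda^{-\delta})\,\Pi_\mu .$$
Here $\chi$ is a fixed cutoff supported in $[-1,-\frac14]$. The last term occurs only if there is an eigenvalue $\mu\in(\lambda-1,\lambda)$, and $\Pi_\mu$ is itself a spectral window with $\nu=1$.

Apply Proposition 4(2) with $4\lambda$ in place of $\lambda$, and with $\varepsilon<\delta-\alpha(p)$. We get
$$\|S^\delta_\lambda\|_{p\to p}\lesssim\sum_\nu(\nu/\lambda)^{\delta-\alpha(p)-\varepsilon}\lesssim1. \qquad∎$$

## 7. Proof of Theorem 2

For $j\ge0$, define
$$\mathfrak M_j^sf(x)=\sup\big\{|m(2^{-j}H)f(x)|:\ \operatorname{supp}m\subset[\tfrac12,2],\ \|m\|_{W^{s,2}}\le1\big\}.$$
We first prove that
$$\Big\|\Big(\sum_{j}(\mathfrak M^s_jf)^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p\qquad\text{for }s>\alpha(p)+\tfrac12. \tag{7.1}$$
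Controlling multipliers by square functions in this way goes back to [CGT]. The summation over scales is in the spirit of [Se].

**Step 1: reduction to $G$.** Choose $\varphi\in C_c^\infty((\frac14,4))$ equal to one on $[\frac12,2]$. Put $P_j=\varphi(2^{-j}H)$ and $f_j=P_jf$. Fix a nonzero cutoff $\chi\ge0$ supported in $[-\frac18,\frac18]$, so that $|\hat\chi|\gtrsim1$ on $[-2,2]$.

For dyadic $R\ge1$, let $Y_{j,R}=(Gf_j)^2$, formed with $\lambda=2^j$ and $\nu=\max(1,2^j/R)$. For $g=f_j$, the left integrand in (4.1) vanishes outside $I$. Hence
$$\int_{|t|\le R}|e^{it2^{-j}H}f_j(x)|^2dt\lesssim R\,Y_{j,R}(x).$$
When $R>2^j$, this also uses the $\pi$-periodicity of $|e^{itH}f_j(x)|$. Fourier inversion and Cauchy–Schwarz now give
$$(\mathfrak M^s_jf)^2\lesssim\sum_RR^{1-2s}Y_{j,R}.$$
So (7.1) follows once we show
$$\Big\|\sum_jY_{j,R}\Big\|_{p/2}\lesssim R^{2\alpha(p)+\varepsilon}\|f\|_p^2. \tag{7.2}$$

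**Step 2: summation over scales.** The case $p=2$ of (7.2) is immediate. Let $p>2$, $k=(p/2)'$, and let $w\ge0$ satisfy $\|w\|_k=1$. For $j\in\mathbb Z$, put
$$w_j(x)=\sup_{r\ge2^{-j/2}}\frac1{|B(x,r)|}\int_{B(x,r)}w .$$
These functions increase with $j$, are bounded by $\mathcal Mw$, and satisfy
$$w_j(x)\le(1+2^{j/2}|x-y|)^dw_j(y). \tag{7.3}$$
By (4.2) with $K=2^j$, and the Gaussian bound (3.2) at $t=0$,
$$\int Y_{j,R}\,w\lesssim\int Y^*_j\,w_j,$$
where $Y_j^*$ is $Y_{j,R}$ formed with the cutoff $\chi^*$.

Let $J=4\log_2(2R)$, and write $w_j=(w_j-w_{j-J})+w_{j-J}$. Telescoping in each residue class modulo $J$ gives $\sum_j(w_j-w_{j-J})^k\le J(\mathcal Mw)^k$. By Hölder's inequality, Proposition 4(1) and (C),
$$\sum_j\int Y_j^*(w_j-w_{j-J})\lesssim JR^{2\alpha(p)+\varepsilon}\Big(\sum_j\|f_j\|_p^p\Big)^{2/p}\lesssim R^{2\alpha(p)+2\varepsilon}\|f\|_p^2.$$

For the other term, we claim that $W=e^{-(2^{-j}+it/\nu)H}$ has norm $O(\langle t\rangle^d)$ on $L^2(w_{j-J})$. Tile $\mathbb R^d$ by cubes $Q$ of side $(R\langle t\rangle)^22^{-j/2}$. By (3.3) and (7.3), the operator $\sum_Q1_{(3Q)^c}W1_Q$ is uniformly bounded on $L^2(w_{j-J})$. For $\sum_Q1_{3Q}W1_Q$, use that $W$ is a contraction on $L^2$ and that $w_{j-J}$ varies by a factor $O(\langle t\rangle^{2d})$ on $3Q$. This proves the claim.

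By (4.3) and (C), it follows that
$$\sum_j\int Y_j^*w_{j-J}\lesssim\int\sum_j|f_j|^2\,\mathcal Mw\lesssim\|f\|_p^2.$$
This proves (7.2), and hence (7.1).

**Step 3: pseudo-multipliers.** Let $\omega\in C_c^\infty(\mathbb R)$ and $\lambda\ge1$. Write $\omega(H/\lambda)=\int a(t)e^{-(1+it)H/\lambda}dt$ with $a$ a Schwartz function. Then (3.2) gives
$$|\omega(H/\lambda)(x,y)|\lesssim\lambda^{d/2}\langle\sqrt\lambda(x-y)\rangle^{-N}. \tag{7.4}$$

Put $m_{j,x}(\mu)=\psi(\mu)m(x,2^j\mu)$, and fix $s'$ with $\alpha(p)+\frac12<s'<s$. Interpolating between $W^{s,2}$ and $L^2$ gives
$$\|m_{j,x}-m_{j,y}\|_{W^{s',2}}\lesssim|x-y|^{\gamma'},\qquad\gamma'=\gamma(1-s'/s)>0.$$
Let $f$ be a finite linear combination of Hermite functions, and let $F_j(x)=[m_{j,x}(2^{-j}H)f](x)$. Then $m(x,H)f=\sum_{j\ge0}F_j$ and $|F_j|\lesssim\mathfrak M_j^{s'}f$. By (C) and (7.1),
$$\Big\|\sum_jP_jF_j\Big\|_p\lesssim\|f\|_p.$$
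Since $\varphi\, m_{j,x}=m_{j,x}$, we also have
$$F_j(x)-P_jF_j(x)=\int P_j(x,y)\,\big[(m_{j,x}-m_{j,y})(2^{-j}H)f\big](y)\,dy.$$
By (7.4), this is $O(2^{-j\gamma'/2}\mathcal M(\mathfrak M_j^{s'}f)(x))$. These errors are summable in $L^p$, so $m(x,H)$ is bounded.

**Step 4: the maximal operator.** Let $\lambda\ge d$, and choose $j$ with $2^{j-1/2}\le\lambda<2^{j+1/2}$. For $\mu\ge0$, write
$$(1-\mu/\lambda)_+^\delta=\omega(\mu/\lambda)+m_\lambda(2^{-j}\mu).$$
Here $\omega\in C_c^\infty(\mathbb R)$ is fixed, while $m_\lambda$ is supported in $[\frac12,2]$ and uniformly bounded in $W^{s,2}$ for each $s<\delta+\frac12$. By (7.4),
$$\sup_\lambda|S_\lambda^\delta f|\lesssim\mathcal Mf+\sup_j\mathfrak M^s_jf.$$
Now (7.1) completes the proof. ∎

## 8. The lower bound

For completeness, here is a short derivation of the Lee–Ryu condition $\delta\ge\frac13((d+1)\sigma-\frac12)$. By duality, let $p\ge2$.

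Suppose that (1.1) holds, and let $\lambda$ be a large eigenvalue. Take a cutoff $\chi$ with $\chi(0)=1$. Then
$$\Pi_\lambda=\chi(H-\lambda)=\int_0^\infty g(t-\lambda)\,t^\delta S_t^\delta\,dt,$$
where $g$ is a constant multiple of the Weyl derivative of $\chi$ of order $\delta+1$. This function is integrable and supported in $(-\infty,1]$. Hence $\|\Pi_\lambda\|_{p\to p}\lesssim\lambda^\delta$.

Put $K=\lambda^{1/3}$, $x_0=\sqrt\lambda\,e_1$ and $u=\Pi_\lambda(x_0,\cdot)$. The one-dimensional Hermite functions satisfy the classical estimates $h_{2k}(0)^2\approx\langle k\rangle^{-1/2}$ and $h_k(x)^2\gtrsim k^{-1/6}$ for $0\le x^2-2k-1\lesssim k^{1/3}$. Keeping only the terms of degree at most $K$ in the last $d-1$ variables, we get $u(x_0)\gtrsim K^{(d-2)/2}$. On the other hand, (4.7) with $\nu=1$ and $t=0$ gives $u(x_0)\lesssim K^{d/(2p)}\|u\|_p$.

Let $t_1,\dots,t_n$ be $1/K$-spaced points in $[\pi/8,\pi/4]$, with $n\approx K$, and set
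$$f=\sum_k e^{(1/K+it_k)\lambda}\,e^{-(1/K+it_k)H}(x_0,\cdot).$$
Then $\Pi_\lambda f=nu$. By (4.7), the summands are bounded by Gaussians of height $O(1)$ and width $O(K^{1/2})$, whose centres are separated by $\gtrsim K^{1/2}$. So $\|f\|_p\lesssim K^{(1+d/2)/p}$. Therefore
$$\lambda^\delta\gtrsim\|\Pi_\lambda\|_{p\to p}\gtrsim K^{d/2-(d+1)/p}=\lambda^{\frac13((d+1)\sigma-\frac12)}.$$
Together with the Euclidean necessary condition, this shows that $\alpha(p)$ cannot be lowered in Theorem 1 or Theorem 2.
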